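\documentclass[a4paper,11pt,reqno]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{notation*}{Notation}
\newtheorem*{plan*}{Plan of the paper}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PR}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\1}{\mathbf 1}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\Sl}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
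\title{Random fields destroy facets: the ground state of the\\ three-dimensional Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
At zero temperature the Wulff crystal of the Ising model on $\Z^3$ is a cube. We prove that in a weak Gaussian random field, however small its strength, the crystal has no facet in any direction. In particular the surface tension is differentiable in the coordinate directions, so the step energy vanishes. The main point is that a facet would keep the width of an interface bounded as a confining gravitational field is removed.
\end{abstract}

\tableofcontents

\section{Introduction}

The random field Ising model (RFIM) on $\Z^3$ has two ordered phases when the field is weak \cite{Imb,BKu,DZ}. Since the 1980s the interface between them has been predicted to be rough for every positive field strength, even at zero temperature \cite{GM,Vil,Fis}. The thermodynamic form of roughness is that the step energy vanishes and the equilibrium crystal has no facet (see \cite{BEF} for these notions). We prove this for the ground state.

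We identify a configuration with its set $E\subset\Z^3$ of plus spins. In an external field $f$ its formal energy is
\begin{equation}\label{eq:H}
H_f(E)=|\partial E|+\sum_{x\in E}f_x,\qquad \partial E=\{(x,y):x\sim y,\ x\in E,\ y\notin E\}.
\end{equation}
Up to an additive constant, $2H_f=-\sum_{x\sim y}\sigma_x\sigma_y+\sum_x f_x\sigma_x$. Let $(\xi_x)$ be independent $N(0,\eps^2)$ variables and write $H=H_\xi$. Let $H^L$ retain the terms of $H$ which involve a site of $\{-L,\dots,L\}^3$, and let $G_L(A)$ be the minimum of $H^L$ over the sets that agree with $A$ outside this cube. The \emph{surface tension} and the \emph{Wulff crystal} are
\begin{equation}\label{eq:tau}
\tau(\nu)=|\nu|\lim_{L\to\infty}\frac{\E G_L(\{x:\nu\cdot x\le0\})-\E G_L(\Z^3)}{\mathrm{area}(\nu^\perp\cap[-L,L]^3)},\qquad
\W=\{q:q\cdot\nu\le\tau(\nu)\ \text{for all }\nu\}.
\end{equation}
For $\eps=0$ one has $\tau(\nu)=\sum_i|\nu_i|$ and $\W=[-1,1]^3$.

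\begin{theorem}\label{thm:main}
There is $\eps_0>0$ such that, for every $\eps\in(0,\eps_0]$, the limit \eqref{eq:tau} exists and defines a norm, and the boundary of $\W$ contains no two-dimensional planar disc. In particular $\tau$ is differentiable at $e_3$, and the step energy vanishes:
\[
\lim_{t\to0}\frac{\tau(e_3+te_1)-\tau(e_3)}{|t|}=0 .
\]
\end{theorem}

The theorem does not exclude line segments in $\partial\W$. Positive temperature and non-Gaussian fields are not treated.

The proof adds to $\xi$ a gravitational field $\mu(\nu\cdot x-s)$. This produces a stack of interfaces indexed by $s$, each of some width $w(\mu)$. The main difficulties, and the ideas which resolve them, are as follows.
\begin{itemize}
\item The argument of Aizenman and Wehr \cite{AW} shows that $w(\mu)\to\infty$ as $\mu\to0$. This alone says nothing about $\tau$, since an interface might wander very slowly and still pay a positive price for each step. Most of the work goes into showing that a facet forces $w(\mu)$ to stay bounded.
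\item A facet provides two divergence-free flows which are almost tangent to all interfaces of the stack. They force these interfaces to be nearly \emph{parallel}, but they leave open a common displacement of the whole stack.
\item We exclude a common displacement by a \emph{reciprocity} property: the influence of the field at $y$ on the spin at $x$ equals that of the field at $x$ on the spin at $y$. It implies that interfaces at a distance much larger than $w$ are nearly uncorrelated.
\item These arguments give convergence in probability, while the energy depends on moments. We bridge the gap by a reverse H\"older inequality. It rests on a deterministic estimate, valid simultaneously for all Cameron--Martin translates of a good field and at all length scales.
\end{itemize}

\noindent{\bf Disordered interfaces.} The closest earlier result known to us is due to Bovier and K\"ulske \cite{BK96}. They exclude translation covariant Gibbs states for a two-dimensional solid-on-solid interface in an independent potential. Dembin, Elboim and Peled \cite{DEP} determine the roughness exponents of a real-valued harmonic approximation to the RFIM interface, in which there is no lattice pinning to overcome. In higher dimensions rigid interfaces can survive weak disorder \cite{BK94,BGP}. None of these results decides whether the RFIM surface tension has a cusp.

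\medskip
\noindent{\bf Differentiability and methods.} For shape functions of \emph{paths} in random media, see the recent works \cite{BE,JRS}. Divergence-free calibrations are used in \cite{CGN} to study the differentiability of periodic surface tensions. Our bulk estimate is the Peierls argument of Ding and Zhuang \cite{DZ}, with the coarse graining of \cite{FFS}. The description of ground states as level sets of one function is standard in total variation minimization \cite{Cha}. Lemma~\ref{lem:ell} is a discrete relative of Allard's constancy lemma \cite{All}. The covering argument in Section~\ref{sec:RH} follows \cite{CP}, and combining pathwise translation estimates with Gaussian isoperimetry is an idea found in \cite{FO}.

\begin{plan*}
Section~\ref{sec:gauss} collects three Gaussian tools. Section~\ref{sec:frame} introduces the pure phases, the flows and the stack of interfaces. Section~\ref{sec:facet} shows that a facet bounds the width, and Section~\ref{sec:end} derives the contradiction. The appendices prove the statements about the pure phases and identify the limit \eqref{eq:tau}.
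\end{plan*}

\begin{notation*}
Sites are written $x=(v,z)\in\Z^2\times\Z$. The sup-norm balls of $\Z^3$ and $\Z^2$ are $B_r(x)$ and $Q_r(v)$, with the centre omitted when it is $0$. The averages of a function over them are $[g]_r(x)$ and $\langle g\rangle_r(v)$. We put $f(A)=\sum_{x\in A}f_x$, and $|A|_v$ is the number of sites of $A$ in the column $\{v\}\times\Z$. The number of edges between $A$ and $A'$ is $e(A,A')$. A component is a nearest-neighbour connected component. Further, $D_ig=g(\cdot+e_i)-g$ and $\dv X=\sum_i(X_i-X_i(\cdot-e_i))$. We regard $X_i(x)=X(x,x+e_i)=-X(x+e_i,x)$ as a function of oriented edges.

A field on $\Z^3$ is \emph{stationary} if it has the form $V(x)=V_0(\xi(\cdot+x))$, and $\E V$, $\|V\|_p$ refer to $V(0)$. The $\ell^2(\Z^3)$ norm is $\|\eta\|$. The constants $C,c$ never depend on $\mu$.
\end{notation*}

\section{Gaussian tools in brief}\label{sec:gauss}

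We use Borell's inequality \cite{Bor} in the following form.

\begin{theorem}\label{thm:borell}
Let $\PR(\xi\in\mathcal G)\ge\frac12$. Outside an event of probability at most $e^{-R^2/2\eps^2}$, one can write $\xi=\tilde\xi+\eta$ with $\tilde\xi\in\mathcal G$ and $\|\eta\|\le R$.
\end{theorem}

\begin{lemma}\label{lem:CM}
For $\eta\in\ell^2$ the map $\zeta\mapsto\E\zeta(\xi+\eta)$ is a bounded linear functional on $L^2(\PR)$. For fixed $\zeta\in L^2$ we have $\E\zeta(\xi+\eta)\to\E\zeta(\xi)$ as $\sup_x|\eta_x|\to0$ with $\|\eta\|$ bounded.
\end{lemma}
\begin{proof}
The Cameron--Martin density has $L^2$ norm $e^{\|\eta\|^2/2\eps^2}$. It is therefore enough to check the limit for bounded continuous functions of finitely many coordinates, where it is clear.
\end{proof}

Let $\hat T(\mathbf n)$ be the coefficients of $T\in L^2$ in the orthonormal Hermite basis, indexed by multi-indices $\mathbf n=(n_x)$. For $U\subset\Z^3$ define the \emph{influence}
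\[
I_U(T)=\sum_{y\in U}I_y(T),\qquad I_y(T)=\sum_{\mathbf n\ne0}\frac{n_y}{|\mathbf n|}\hat T(\mathbf n)^2 .
\]
Then $I_U^{1/2}$ is a seminorm which vanishes on functions of $\xi|_{U^c}$, and $I_U+I_{U^c}=\Var$. By Cauchy--Schwarz,
\begin{equation}\label{eq:cov}
|\Cov(T,T')|\le\big(I_U(T)\Var T'\big)^{1/2}+\big(I_{U^c}(T')\Var T\big)^{1/2}.
\end{equation}

\begin{lemma}[Reciprocity]\label{lem:rec}
Let $\Gamma_L$ be Lipschitz functions of finitely many coordinates, and suppose that $\partial\Gamma_L/\partial\xi_x\to\sigma_x$ in $L^2$ for each $x$. Then $I_y(\sigma_x)=I_x(\sigma_y)$.
\end{lemma}
\begin{proof}
For $x\ne y$, both $\sqrt{n_y+1}\,\hat\sigma_x(\mathbf n+\delta_y)$ and $\sqrt{n_x+1}\,\hat\sigma_y(\mathbf n+\delta_x)$ are the limit of
\[
\eps^{-1}\sqrt{(n_x+1)(n_y+1)}\,\hat\Gamma_L(\mathbf n+\delta_x+\delta_y).
\]
Square, divide by $|\mathbf n|+1$ and sum over $\mathbf n$.
\end{proof}

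\section{The framework}\label{sec:frame}

By homogeneity and lattice symmetry we may fix $\nu=(-\alpha,1)$ with $\alpha\in[-1,1]^2$. We call $\ell(x)=\nu\cdot x$ the height of $x$.

\subsection{Ground states}

A set is a \emph{ground state} for $f$ if no finite modification lowers $H_f$. By the usual monotonicity of ferromagnets, there are a largest and a smallest ground state. They decrease with $f$, and they are the local limits of the extremal finite-volume minimizers with full and with empty exterior.

\begin{lemma}\label{lem:ex}
Let $E$ be a ground state for $f$.
\begin{enumerate}
\item[(a)] For any set $E'$ and any finite $A\subset E\setminus E'$,
\[
H_f(E'\cup A)-H_f(E')\le 2e\big(A,E\setminus(E'\cup A)\big).
\]
If $E'$ is a ground state for $f'$, then $(f-f')(A)$ obeys the same bound.
\item[(b)] Let $E'$ be a ground state for $f'$. Let $G$ be a union of components of $E\setminus E'$ on which $f-f'\ge t+\eta$, where $t>0$ and $\eta\in\ell^2$. Then $|G|\le\|\eta\|^2/t^2$.
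\end{enumerate}
\end{lemma}
\begin{proof}
(a) Add $H_f(E\setminus A)-H_f(E)\ge0$ to the left side. The field terms cancel. An edge from $A$ to $y\notin A$ contributes $2$ if $y\in E\setminus E'$, and at most $0$ otherwise. The second claim uses $H_{f'}(E'\cup A)\ge H_{f'}(E')$.

(b) With $A_n=G\cap B_n$, part (a) gives $t|A_n|\le\|\eta\||A_n|^{1/2}+12|A_{n+1}\setminus A_n|$. If $G$ were infinite, $|A_n|$ would grow exponentially. So $G$ is finite, and we take $n$ large.
\end{proof}

\subsection{The pure phases}

Let $E^-\subset E^+$ be the smallest and the largest ground state for $\xi$. Put $\D=E^+\setminus E^-$ and $\rho=\PR(0\in\D)$. For a finite connected set $K$, let $\bar K$ be $K$ with its holes filled. The next two statements are proved in Appendix~\ref{app:bulk}.

\begin{proposition}\label{prop:P}
For small $\eps$ there is a stationary field $N\ge1$, with all moments finite, such that the following holds almost surely.
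\begin{enumerate}
\item[(i)] A component of $E^-$ or of $\Z^3\setminus E^+$ containing $x$ has fewer than $N(x)$ sites.
\item[(ii)] If $K\ni x$ is finite, $|K|\ge N(x)$, and $K$ is a component of $E^-\cup K$, then
\[
H(E^-\cup K)-H(E^-)\ge\tfrac12|\partial\bar K|\ge|K|^{2/3}.
\]
\end{enumerate}
Moreover $\rho\to1$ as $\eps\to0$.
\end{proposition}

Let $\F_k$ be the family of all unions of components of ground states, for all fields $f$ with $\sum_{B_k}|f-\xi|\le k^{5/2}$. At most places such a set looks like a pure phase.

\begin{lemma}\label{lem:loc}
There are radii $R=R(k)\to\infty$ with $R=o(k)$, and functions $h_F:\Z^3\to\{0,1\}$, such that for every bounded stationary $V$ vanishing off $\D$,
\begin{equation}\label{eq:loc}
\E\max_{F\in\F_k}k^{-3}\sum_{x\in B_k}\big|[V\1_F]_R(x)-h_F(x)\,\E V\big|\longrightarrow0\qquad(k\to\infty).
\end{equation}
If $\E V=0$, then $\Theta_k(V)=k^{-3}\max|V(F\cap\Omega)|$ tends to $0$ in $L^2$. Here the maximum is over $F\in\F_k$ and convex $\Omega\subset[-k,k]^3$.
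\end{lemma}

\subsection{Flows and gravity}

A \emph{flow} is a stationary field $X=(X_1,X_2,X_3)$ with $|X_i|\le1$. The \emph{slack} of a set is the sum of nonnegative terms $\Sl^X(E)=\sum_{e\in\partial E}(1-X(e))$. By the divergence theorem,
\begin{equation}\label{eq:cal}
H_f(E)=\Sl^X(E)+(f+\dv X)(E),
\end{equation}
in the sense that both sides change equally under finite modifications.

For $\mu\ge0$ let $X^\mu$ minimize $\frac12\E(\xi+\dv X)^2-\mu\,\nu\cdot\E X$ among flows. It exists by weak compactness. Put $U^\mu=\xi+\dv X^\mu+\mu\ell$. The first-order condition reads
\begin{equation}\label{eq:sat}
X^\mu_iD_iU^\mu=|D_iU^\mu| .
\end{equation}
By \eqref{eq:cal}, the sets $\{U^\mu<b\}$ and $\{U^\mu\le b\}$ are ground states for $\xi+\mu\ell-b$, for every $b$. By Lemma~\ref{lem:ex}(b) with $\eta=0$, they are the smallest and the largest. In particular $U^\mu$ is unique. With $m=U^0$ we get $E^-=\{m<0\}$ and $\D=\{m=0\}$. For $\mu>0$ define
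\[
u=U^\mu/\mu=\ell+m/\mu+\varphi,\qquad E^s=\{u\le s\}.
\]
Thus $E^s$ is the largest ground state for $\xi+\mu(\ell-s)$. The field $\varphi$ is stationary and $|\varphi|\le12/\mu$. The symmetry $\xi\mapsto-\xi(-\,\cdot)$ reverses the signs of $m(0)$ and $\varphi(0)$, so $\E\varphi\1_\D=0$.

Let $\X$ be the convex set of flows with $\dv X=m-\xi$. The value of $\E X\cdot Dm$ is the same for all $X\in\X$, so all of them satisfy $X_iD_im=|D_im|$. Hence the difference $Y$ of two elements of $\X$ is divergence free and vanishes on the edges across which $m$ changes. On a finite component of $\{m>0\}$ or $\{m<0\}$ we have $\sum Y_i=-\sum x_i\dv Y=0$. By Proposition~\ref{prop:P}(i) and mass transport,
\begin{equation}\label{eq:YD}
\dv(Y\1_\D)=0,\qquad \E Y\1_\D=\E Y .
\end{equation}

Call $X\in\X$ \emph{optimal} if it maximizes $\nu\cdot\E X$. For such an $X$ and a stationary $\psi\in L^2$, put $u'=\ell+m/\mu+\psi$ and
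\[
\mathcal E_\mu(\psi)=\E\sum_i\big(|D_iu'|-X_iD_iu'\big)+\frac\mu2\E\psi^2,\qquad\gamma=\gamma(\mu)=\mathcal E_\mu(\varphi).
\]
Summation by parts shows that $\mathcal E_\mu$ does not depend on the choice of the optimal $X$.

\begin{lemma}\label{lem:gamma}
The field $\varphi$ minimizes $\mathcal E_\mu$, and $\gamma(\mu)\to0$ as $\mu\to0$.
\end{lemma}
\begin{proof}
We have $|D_iu'|\ge X^\mu_iD_iu'$ and $\dv(X^\mu-X)=\mu\varphi$. Therefore
\[
\mathcal E_\mu(\psi)\ge\nu\cdot\E(X^\mu-X)-\E\varphi m-\mu\E\varphi\psi+\tfrac\mu2\E\psi^2 .
\]
The right side is smallest at $\psi=\varphi$, where equality holds by \eqref{eq:sat}. Moreover $\mu\E\varphi m=\E(X-X^\mu)\cdot Dm\ge0$, so that $\frac\mu2\E\varphi^2\le\gamma\le\nu\cdot\E(X^\mu-X)$. Thus $\mu\varphi\to0$ in $L^2$, and weak limits of $X^\mu$ belong to $\X$. Since $X$ is optimal, $\gamma\to0$.
\end{proof}

\begin{proposition}\label{prop:W}
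The limit \eqref{eq:tau} exists, $\tau$ is a norm, and $\W=\{\E X:X\in\X\}$.
\end{proposition}
\begin{proof}
See Appendix~\ref{app:W}.
\end{proof}

\subsection{The width of the interface}

Since $E^s$ has small droplets at all heights, we have to separate the interface from them. Let $F^s$ be the union of the components of $E^s$ which meet $\{\ell\le s+1\}$. Let $F_*^s$ be the union of the components of $\Z^3\setminus E^s$ which meet $\{\ell\ge s-1\}$. The first set increases with $s$ and the second decreases. Define the \emph{displaced set} and the \emph{width} by
\begin{gather*}
\mathfrak D^s=(F^s\cap\{\ell>s\})\cup(F_*^s\cap\{\ell\le s\}),\\
\Phi(x)=\sup\{|\ell(x)-s|:x\in\mathfrak D^s\},\qquad w=w(\mu)=1+\|\Phi\|_3,
\end{gather*}
with $\sup\emptyset=0$. By Lemma~\ref{lem:ex}(b) with $\eta=0$,
\begin{equation}\label{eq:rest}
E^s\setminus F^s\subset E^-,\qquad (\Z^3\setminus E^s)\setminus F^s_*\subset\Z^3\setminus E^+ .
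\end{equation}
Hence $\D\cap(E^s\triangle\{\ell\le s\})\subset\mathfrak D^s$, and $|\varphi|\le\Phi$ on $\D$.

\begin{lemma}\label{lem:w}
All moments of $\Phi$ are finite, $\|\Phi\|_1=o(\mu^{-1/2})$ as $\mu\to0$, and
\begin{equation}\label{eq:dyadic}
\gamma(2\mu)\le\gamma(\mu)+C\mu\, w(\mu)^2 .
\end{equation}
\end{lemma}
\begin{proof}
For stationary $V$ put $V^*(x)=\max_{B_{N(x)}(x)}|V|$. Since $V^*(0)^p\le\sum_y|V(y)|^p\1_{N(0)\ge|y|_\infty}$, H\"older's inequality gives $\|V^*\|_p\le C\|V\|_q$ for $p<q$.

Let $x\in F^s$ with $\ell(x)>s$. Follow a path in $E^s$ from $x$ to $\{\ell\le s+1\}$. By Proposition~\ref{prop:P}(i), within distance $N(x)$ it either ends or visits a site $y$ with $m(y)\ge0$. At such a site $\ell(y)-s\le|\varphi(y)|$. The case $x\in F^s_*$ is symmetric. So $\Phi\le CN+\varphi^*$, and the first two claims follow from $|\varphi|\le12/\mu$ and $\mu\E\varphi^2\le2\gamma$.

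For \eqref{eq:dyadic} let $u'=u$ on $\D$. On a component $K$ of $\{m>0\}$ let
\[
u'=\frac m{2\mu}+\max\{\ell(y)+|\varphi\1_\D|(y):y\in K\text{ or }y\sim K\}.
\]
On a component of $\{m<0\}$ use the minimum of $\ell-|\varphi\1_\D|$ instead. Along an edge not contained in $\D$, the function $u'$ increases if $m$ does and is constant if $m$ is. Such edges contribute nothing to $\mathcal E_{2\mu}(\psi)$, where $\psi=u'-\ell-m/2\mu$. Finally $|\psi|\le CN+(\varphi\1_\D)^*$, so $\|\psi\|_2\le Cw$. Apply Lemma~\ref{lem:gamma}.
\end{proof}

\begin{lemma}\label{lem:dens}
There is an absolute constant $c_1\in(0,1)$ with the following property. If $x\in F^s$, $\ell(x)\ge s+k$ and $N(x)\le k/100$, then $|F^s\cap B_{k/10}(x)|\ge c_1k^3$.
\end{lemma}
\begin{proof}
For integers $k/100\le r\le k/10$ let $K_r$ be the component of $x$ in $F^s\cap B_r(x)$. It reaches the boundary of $B_r(x)$, so $|K_r|\ge N(x)$. Apply Lemma~\ref{lem:ex}(a) to $E^s$, $E^-$ and $A=K_r\setminus E^-$, noting that $\ell\ge s$ on $A$. Together with Proposition~\ref{prop:P}(ii), this gives
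\[
|K_r|^{2/3}\le H(E^-\cup K_r)-H(E^-)\le12\big(|K_{r+1}|-|K_r|\big).
\]
So $|K_r|^{1/3}$ increases by an absolute constant at each step.
\end{proof}

From now on $\eps$ is so small that Proposition~\ref{prop:P} holds and $21^3(1-\rho)<c_1/4$.

\subsection{A random level}

To treat all directions at once, let $S$ be uniform on $[0,1)$ and independent of $\xi$. Write $\bP,\bE$ for the joint law. With $x_v=(v,\lfloor S+\alpha\cdot v\rfloor)$, the maps
\[
(\xi,S)\mapsto\big(\xi(\cdot+x_v),\,S-\ell(x_v)\big)
\]
form a measure preserving action of $\Z^2$. In the coordinates $\xi(x_v+ze_3)$ it is the product of a Bernoulli shift and a rotation. Its invariant functions therefore depend on $S$ only. Let $\Psi(x,s)\ge0$ be covariant, meaning that it equals $\Psi(0,s-\ell(x))$ evaluated at $\xi(\cdot+x)$. Then its column sums at level $S$ are stationary under this action, and
\begin{equation}\label{eq:col}
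\bE\sum_z\Psi((v,z),S)=\int_\R\E\Psi(0,s)\,ds .
\end{equation}
The same holds at the levels $S+t$.

We record three consequences. First, $\bE|E^{S+t}\setminus E^S|_v=t$ for $t>0$.

Second, let $d_v^{s,M}=|\mathfrak D^s\cap\{|\ell-s|\ge M\}|_v$ and $d^s_v=d_v^{s,0}$. The heights in a column are spaced by one, so $(d_v^{s,M})^p\le C\sum(1+|\ell-s|)^{p-1}$, the sum being over the sites counted. Hence
\begin{equation}\label{eq:d}
\bE(d_v^{S,M})^p\le C\,\E(1+\Phi)^p\1_{\Phi\ge M},\qquad 1\le p\le4 .
\end{equation}

Third, fix an optimal $X$ and let $\Sl_v(E)$ be the slack of $E$ on the edges touching the column $v$. Put
\[
\zeta_v^s=\Sl_v(E^s)+\mu\sum_{x=(v,z)\notin E^s}\big(\varphi(x)-u(x)+s\big)_+ .
\]
The slack of $E^s$ on one edge integrates over $s$ to $|D_iu|-X_iD_iu$. So \eqref{eq:col} gives
\begin{equation}\label{eq:zeta}
\bE\zeta^S_v\le2\gamma .
\end{equation}

\section{A facet bounds the width}\label{sec:facet}

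In this section we assume that the face $\{q\in\W:q\cdot\nu=\tau(\nu)\}$ contains a disc. Constants may depend on $\eps$, on $\nu$ and on this disc.

\subsection{Tangential flows}

By Proposition~\ref{prop:W} there are optimal flows $X^{i,\pm}$, $i=1,2$, with means $q_0\pm c_0(e_i+\alpha_ie_3)$ for some $c_0>0$. Let $X$ be the average of these four flows. All slacks in this section refer to $X$. Put
\[
Y^i=\frac\rho{2c_0}(X^{i,+}-X^{i,-})\1_\D,\qquad V^{ij}=Y^i_j-\delta_{ij}\1_\D\qquad(i,j=1,2).
\]
By \eqref{eq:YD}, $\dv Y^i=0$ and $\E V^{ij}=0$. Since $X\pm\frac14(X^{i,+}-X^{i,-})$ are flows, $|Y^i|\le C(1-|X|)$ on every edge. We write $\Theta_k=\sum_{i,j}\Theta_k(V^{ij})$.

For a divergence-free $Y$ and any set $A$,
\begin{equation}\label{eq:leib}
\dv(Y\1_A)(x)=\sum_jY_j(x-e_j)\big(\1_A(x)-\1_A(x-e_j)\big).
\end{equation}
If $A$ has finite columns, define planar vector fields by $J^i_j[A](v)=\sum_z(Y^i_j\1_A)(v,z)$. Then
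\begin{equation}\label{eq:Jg}
J^i_j[A](v)=\delta_{ij}|A\cap\D|_v+\sum_z(V^{ij}\1_A)(v,z).
\end{equation}
Suppose that, over $Q_1(v)$, the set $A$ is a Boolean combination of $E_1,\dots,E_p$. Summing \eqref{eq:leib} over the column gives
\begin{equation}\label{eq:divJ}
|\dv J^i[A](v)|\le C\sum_{l\le p}\Sl_v(E_l).
\end{equation}
The following lemma turns \eqref{eq:Jg} and \eqref{eq:divJ} into information on the thickness $|A\cap\D|_v$. Let $P=1+\Delta/4d$ be the lazy random walk operator on $\Z^d$.

\begin{lemma}\label{lem:ell}
Let $g$ and $J^i=ge_i+\beta^i$, $i=1,\dots,d$, be finitely supported on $\Z^d$. Put $a=\sum_i\|\dv J^i\|_{\ell^1}$ and $b=\sum_i\|\beta^i\|_{\ell^2}$.
\begin{enumerate}
\item[(i)] If $d=2$, then $|\{g\ge t\}|\le C(a^2+b^2)/t^2$ for $t>0$.
\item[(ii)] For $n\ge1$, $g-P^ng=g_1+g_2$ with $\|g_1\|_{\ell^1}\le C\sqrt n\,a$ and $\|g_2\|_{\ell^2}\le Cb$.
\end{enumerate}
Part (ii) also holds for stationary fields, with $L^1$ and $L^2$ norms.
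\end{lemma}
\begin{proof}
We have $\Delta g=\sum_iD_i\dv J^i-\sum_iD_i\dv\beta^i$. For (i), convolve with the potential kernel to write $g=g_1+g_2$ accordingly. Plancherel's theorem gives $\|g_2\|_{\ell^2}\le Cb$. The gradient of the kernel is bounded by $C/(1+|v|)$, so $\sum_U|g_1|\le Ca|U|^{1/2}$ for finite $U$. Take $U=\{g\ge t\}$.

For (ii) use $g-P^ng=-\frac1{4d}\sum_{l<n}P^l\Delta g$. The kernel of $D_iP^l$ has $\ell^1$ norm at most $C(1+l)^{-1/2}$. The Fourier multipliers of $\sum_{l<n}P^lD_iD_j$ are bounded uniformly in $n$. Both bounds apply to stationary fields as well.
\end{proof}

\subsection{A reverse H\"older inequality}\label{sec:RH}

\begin{proposition}\label{prop:RH}
If $\gamma\le\mu w^{9/4}$, then $\|\Phi\|_4\le Cw$.
\end{proposition}
\begin{proof}
By symmetry it suffices to bound $\Phi_+(x)=\sup\{(\ell(x)-s)_+:x\in F^s\}$. Fix a small $\theta\in(0,c_1/9)$. Let $k\ge\lambda w$ be an integer, where $\lambda$ is large depending on $\theta$. The constants $C$ below depend on neither $\theta$ nor $k$. Put
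\[
t_v=|F^S\cap\{\ell>S+k-1\}|_v,
\]
and call $v$ \emph{high} if $|F^S\cap B_{k/10}(x_v+2ke_3)|\ge c_1k^3$. We claim that, outside an event of probability $e^{-ck^{2/5}}$, for all integers $r\ge k$,
\begin{equation}\label{eq:claim}
\langle t\rangle_{8r}(0)\le\theta k\quad\Longrightarrow\quad Q_{2r}\text{ contains at most }C\theta^2r^2\text{ high points.}
\end{equation}

\emph{Step 1: good fields.} Define
\[
\beta_v=\frac{d_v^{S+k}+d_v^{S+3k}}k+\Theta_{10k}\big(\xi(\cdot+x_v)\big)+\1\big\{|B_{10k}(x_v)\setminus\D|>c_1k^3/2\big\}.
\]
By \eqref{eq:d}, Lemma~\ref{lem:loc} and the ergodic theorem, $\bE\beta_0^2$ is as small as we wish if $\lambda$ is large. By \eqref{eq:zeta} and Wiener's maximal ergodic inequality, the bounds
\begin{equation}\label{eq:good}
\sup_r\langle\beta^2\rangle_r(0)\le\theta^2,\qquad\sup_r\langle\zeta^{S+k}+\zeta^{S+3k}\rangle_r(0)\le C\gamma
\end{equation}
hold with $\bP$-probability at least $\frac12$. Fix a value $s_0$ of $S$ for which the set $\mathcal G$ of fields satisfying them has probability at least $\frac12$. By Theorem~\ref{thm:borell} it is enough to prove \eqref{eq:claim} for every value $s\in[0,1)$ of $S$ and every
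\[
\xi=\tilde\xi+\eta,\qquad\tilde\xi\in\mathcal G,\quad\|\eta\|\le k^{1/5}.
\]
In Steps 2--4, the sets $E=E^s$ and $F=F^s$, the numbers $t_v$ and the high points refer to $(\xi,s)$. Everything else refers to $(\tilde\xi,s_0)$.

\emph{Step 2: the set between two reference interfaces.} Let
\begin{gather*}
E_1=E^{s_0+k},\qquad E_3=E^{s_0+3k},\qquad\Sigma=\{k<\ell-s_0\le3k\},\\
G=F\cap F_*^{s_0+k},\qquad g(v)=|G\cap E_3\cap\D|_v .
\end{gather*}
The set $G$ is a union of components of $E\setminus E_1$, and $|G|_v\le t_v+k\beta_v$. The hypothesis of \eqref{eq:claim} therefore gives
\begin{equation}\label{eq:vol}
\sum_{v\in Q_{8r}}|G|_v\le C\theta kr^2 .
\end{equation}
Moreover, by \eqref{eq:rest},
\begin{equation}\label{eq:agree}
G\cap E_3\cap\D\ \text{ and }\ F\cap\Sigma\cap\D\ \text{ agree outside }\ \mathfrak D^{s_0+k}\cup\mathfrak D^{s_0+3k}.
\end{equation}
So a high point satisfies $\langle g\rangle_k\ge c_1k/40$ or $\beta+\langle\beta\rangle_k\ge c_1/40$. By \eqref{eq:good}, the second alternative holds at no more than $C\theta^2r^2$ points of $Q_{2r}$. It remains to count the first.

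\emph{Step 3: large scales.} By Lemma~\ref{lem:ex}(b), $|G|\le k^{2/5}/(\mu(k-1))^2$. If $\mu r\ge\theta^{-1}k^{-13/10}$, this is at most $C\theta^2kr^2$, and Markov's inequality gives the claim.

\emph{Step 4: small scales.} Let $\mu r<\theta^{-1}k^{-13/10}$. Since $w\le k$, we get $\gamma r\le\theta^{-1}k^{19/20}\le\theta k$. By \eqref{eq:vol} there is $r'\in[6r,8r)$ such that $A=G\cap(Q_{r'}\times\Z)$ satisfies $e(A,G\setminus A)\le C\theta kr$. The set $E$ is a ground state for $f=\tilde\xi+\eta+\mu(\ell-s)$. So Lemma~\ref{lem:ex}(a) and \eqref{eq:cal} give
\[
\Sl^X(E_1\cup A)-\Sl^X(E_1)+\sum_A\big(m+\mu(\ell-s)\big)+\eta(A)\le C\theta kr .
\]
Here $|\eta(A)|\le k^{1/5}(C\theta kr^2)^{1/2}\le\theta kr$. Also $m+\mu(\ell-s)\ge\mu(u-s_0-k-\varphi)$, so the sum over $A$ is at least $-\sum_{Q_{8r}}\zeta_v^{s_0+k}$. With \eqref{eq:good} and $\gamma r\le\theta k$ we obtain
\[
\sum_{v\in Q_{6r}}\big(\Sl_v(E_1\cup A)+\Sl_v(E_1)+\Sl_v(E_3)\big)\le C\theta kr .
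\]
Over $Q_{6r}$, the set $G\cap E_3$ is a Boolean combination of these three sets.

Let $0\le\chi\le1$ equal $1$ on $Q_{2r}$, vanish off $Q_{4r}$ and have gradient at most $1/r$. Put $J^i=\chi\,\langle J^i[G\cap E_3]\rangle_k$. By \eqref{eq:divJ} and \eqref{eq:vol},
\[
\|\dv J^i\|_{\ell^1}\le C\theta kr .
\]
Since $r\ge k$, the sum of $|f-\tilde\xi|$ over $B_{10k}(x_v)$ is at most $Ck^{17/10}+C\mu k^4\le k^{5/2}$. So the definition of $\Theta_{10k}$ applies to $F$ in each of these boxes. Take $\Omega$ to be the part of $\Sigma$ above $Q_k(v)$. Then \eqref{eq:Jg} and \eqref{eq:agree} give
\[
\big|J^i-\chi\langle g\rangle_ke_i\big|\le Ck\chi\,(\beta+\langle\beta\rangle_k).
\]
The right side has $\ell^2$ norm at most $C\theta kr$. By Lemma~\ref{lem:ell}(i), $\chi\langle g\rangle_k\ge c_1k/40$ at no more than $C\theta^2r^2$ points. This proves the claim.

\emph{Step 5: covering.} A high point has $\langle t\rangle_k(v)>\theta k$. Let $r(v)\ge k$ be the largest radius with $\langle t\rangle_r(v)>\theta k$. It is finite by the ergodic theorem, since $\bE[t_0|S]\le1+\E\Phi<\theta k$.

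Consider the high points $v$ of a large square at which the translate of \eqref{eq:claim} holds and $r(v)\le r_0$. In order of decreasing radius, select disjoint squares $Q_{r(v)}(v)$. The doubled squares cover all the points considered, and $\langle t\rangle_{8r(v)}(v)\le\theta k$ by maximality. So the number of these points is at most
\[
C\theta^2\sum_{v\text{ selected}}r(v)^2\le\frac{C\theta}k\sum_{v\text{ selected}}\ \sum_{v'\in Q_{r(v)}(v)}t_{v'} .
\]
Take expectations, let the large square grow, and then let $r_0\to\infty$. This gives
\[
\bP(0\text{ is high})\le C\theta k^{-1}\bE t_0+e^{-ck^{2/5}}.
\]
By \eqref{eq:col}, $\bE t_0=\E(\Phi_+-k+1)_+$. If $\Phi_+(2ke_3)>2k$ and $N(2ke_3)\le k/100$, then $0$ is high by Lemma~\ref{lem:dens}. Therefore
\[
\PR(\Phi_+>2k)\le C\theta k^{-1}\E(\Phi_+-k+1)_++Ck^{-10}\qquad(k\ge\lambda w).
\]
Multiplying by $k^3$ and summing gives $\E\Phi_+^4\le C(\lambda w)^4+C\theta\,\E\Phi_+^4$. The moment is finite by Lemma~\ref{lem:w}, so the last term is absorbed for small $\theta$.
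\end{proof}

\subsection{Parallel and uncorrelated interfaces}

\begin{proposition}\label{prop:key}
There is no sequence $\mu\to0$ along which $w\to\infty$ and $\gamma\le\mu w^{9/4}$.
\end{proposition}
\begin{proof}
Suppose there is one. All limits below are taken along it. By Proposition~\ref{prop:RH} and interpolation, $w\le C\|\Phi\|_1$. Hence $\mu w^2\to0$ by Lemma~\ref{lem:w}. Define the signed displacement and its local average by
\[
\phi^s_v=\sum_z\big(\1_\D(\1_{E^s}-\1_{\ell\le s})\big)(v,z),\qquad\psi^s=\langle\phi^s\rangle_w(0).
\]
Since $|\phi_v^s|\le d_v^s$, \eqref{eq:d} gives $\|\phi^S_v\|_4\le Cw$. The mean $\E\phi^s_v$ is a Riemann sum, with mesh one, of a function with total variation at most $2$ and integral $-\E\varphi\1_\D=0$. So $|\E\phi^s_v|\le2$.

\emph{Step 1: reduction to magnetizations.} Fix $\lambda\ge10$ and put $M=\lambda w$. For a finitely supported probability vector $p$ on $\Z^2$, let
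\[
T_p^s[E]=\sum_vp(v)\,\big|E\cap\{|\ell-s|\le M\}\big|_v,\qquad T^s_p=T^s_p[E^s].
\]
Then, uniformly in $p$,
\begin{equation}\label{eq:T}
\Big\|T^S_p-\bE[T^S_p|S]-\sum_vp(v)\phi^S_v\Big\|_2\le\frac{Cw}\lambda+o(w).
\end{equation}
Indeed, the sites with $|\ell-S|>M$ contribute at most $Cw/\lambda$ to $\phi^S_v$ in $L^2$, by \eqref{eq:d}. Inside the window and off $\D$, the sets $E^S$ and $E^-$ agree unless $0<|m|\le\mu|\varphi|+\mu M$. This has probability $o(1)$. What remains is $T^S_p[E^-\cup(\D\cap\{\ell\le S\})]$. By the ergodic theorem in each column, it is within $o(w)$ of its conditional mean.

\emph{Step 2: large-scale averages vanish.} Let $n=\lceil\mu^{-2}w^{-11/4}\rceil$, and let $p$ be the kernel of $g\mapsto P^n\langle g\rangle_w(0)$. Then $p\le C/n$. Put $t=w^{19/20}$. Lemma~\ref{lem:ex}(b) gives
\[
T^s_p[E^{s-t}(\xi+\eta)]-Cw^{17/20}\|\eta\|^2\le T^s_p[E^s(\xi)]\le T^s_p[E^{s+t}(\xi+\eta)]+Cw^{17/20}\|\eta\|^2 .
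\]
Apply Theorem~\ref{thm:borell} to the events that $T^s_p$ lies below, respectively above, its median. With probability tending to one, this median lies within $o(w)$ of the interval from $T^s_p[E^{s-t}]$ to $T^s_p[E^{s+t}]$. The interval contains $T^s_p$, and for $s=S$ its mean length is at most $2t$. Since $0\le T^S_p\le2M+1$, it follows that $\|T_p^S-\bE[T^S_p|S]\|_2=o(w)$. As $\lambda$ is arbitrary, \eqref{eq:T} yields
\begin{equation}\label{eq:large}
\|P^n\langle\phi^S\rangle_w\|_2=o(w).
\end{equation}
The same holds at the level $S+b$ for any integer $b$, by a vertical translation.

\emph{Step 3: distant interfaces are parallel.} Let $b=\lceil\lambda^3w\rceil$ and $A=E^{S+b}\setminus E^S$. Apply the stationary form of Lemma~\ref{lem:ell}(ii) to
\[
J^i=\langle J^i[A]\rangle_w,\qquad g=\big\langle|A\cap\D|_{\cdot}\big\rangle_w .
\]
By \eqref{eq:divJ} and \eqref{eq:zeta}, $\sqrt n\,\|\dv J^i\|_1\le C\sqrt n\,\gamma\le Cw^{7/8}$.

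Next, $\|J^i-ge_i\|_2=o(w)$. To see this, split the error in \eqref{eq:Jg} at $|\ell-S|=\lambda'w$, where $\lambda'\ge3\lambda^3$. The outer part has $L^2$ norm at most $Cw/\lambda'$, by \eqref{eq:d}. Since $\mu w^2\to0$, both $E^S$ and $E^{S+b}$ belong to $\F_k$ for $k=\lceil10\lambda'w\rceil$. So the inner part is $o(w)$ by Lemma~\ref{lem:loc}. Now let $\lambda'\to\infty$.

We conclude that $\|g-P^ng\|_1=o(w)$. By the ergodic theorem, $|A\cap\D|_v=\phi_v^{S+b}-\phi^S_v+\rho b+o(w)$ in $L^1$. With \eqref{eq:large} and the $L^4$ bound this gives
\begin{equation}\label{eq:par}
\|\psi^{S+b}-\psi^S\|_2=o(w).
\end{equation}

\emph{Step 4: distant interfaces are uncorrelated.} Let $\sigma^s_x=\1_{E^s}(x)$. In a finite volume, the indicator of the minimizer is almost surely the gradient of the minimal energy. So Lemma~\ref{lem:rec} applies, and with a translation it gives
\[
I_y(\sigma^s_0)=I_0(\sigma_y^s)=I_{-y}\big(\sigma_0^{s-\ell(y)}\big).
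\]
Put $U^s=\{|\ell-s|\ge b/2\}$. A change of variables yields
\begin{equation}\label{eq:swap}
\int_{|s|\le M}I_{U^s}(\sigma^s_0)\,ds=\int_{|s|\ge b/2}I_{\{|\ell-s|\le M\}}(\sigma^s_0)\,ds .
\end{equation}
Let $s\le-b/2$. Let $\sigma'$ indicate that $0$ belongs to the minimizer of $H_{\xi+\mu(\ell-s)}$ among the subsets of $B_{|s|/10}$. This minimizer is almost surely unique and is contained in $E^s$. By Lemma~\ref{lem:ex}(a) it contains every component of $E^s$ lying in $B_{|s|/10}$. By \eqref{eq:rest}, $\sigma'=\sigma_0^s$ unless $\Phi(0)\ge|s|$ or $N(0)\ge|s|/10$. Also $\sigma'$ does not depend on the field in $\{|\ell-s|\le M\}$. So the last integrand in \eqref{eq:swap} is at most
\[
\PR(\sigma'\ne\sigma^s_0)\le\PR(\Phi\ge|s|)+\PR(N\ge|s|/10).
\]
The case $s\ge b/2$ is symmetric. Hence \eqref{eq:swap} is at most $Cw^2/b$.

Now let $p$ be uniform on $Q_w$. By Cauchy--Schwarz and \eqref{eq:col},
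\[
\bE I_{U^S}(T_p^S)\le CMw^2/b\le Cw^2/\lambda^2,
\]
where influences are computed for fixed $S$. The same bound holds at the level $S+b$. The complement of $U^S$ lies in $U^{S+b}$, and $\bE\Var(T^S_p|S)\le Cw^2$ by \eqref{eq:T}. Thus \eqref{eq:cov} and \eqref{eq:T} give
\[
|\bE\psi^S\psi^{S+b}|\le Cw^2/\lambda+o(w^2).
\]
Compare with \eqref{eq:par} and let $\lambda\to\infty$. We find
\begin{equation}\label{eq:psi}
\|\psi^S\|_2=o(w).
\end{equation}

\emph{Step 5: there is no cancellation in $\psi^S$.} We show that $E^S$ resembles a half-space on the scale $w$. Let $X'\in\X$ minimize $\nu\cdot\E X'$, and put $Y^3=(X-X')\1_\D$. The means of $Y^1$ and $Y^2$ span $\nu^\perp$, while $\nu\cdot\E Y^3=2\tau(\nu)>0$.

Let $k=\lceil\lambda w\rceil$, and let $h=h_{E^S}$ be as in Lemma~\ref{lem:loc}. Pass to a subsequence along which, almost surely, the slack of $E^S$ in $B_{2k}$ is $o(w^2)$ and
\[
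\sum_{B_k}\big|[Y^i\1_{E^S}]_R-h\,\E Y^i\big|^2=o(w^3),\qquad i=1,2,3 .
\]
This is possible by \eqref{eq:zeta} and \eqref{eq:loc}. By \eqref{eq:leib}, the slack controls $|\dv(Y^i\1_{E^S})|$ for $i=1,2$. It also controls the positive part of $\dv(Y^3\1_{E^S})$, because $-Y^3\le1-X$ on each edge. By the divergence theorem, the negative part then has mass $O(w^2)$.

Multiply by a cutoff $\chi$ on the scale $w$, and take linear combinations of the three fields. Lemma~\ref{lem:ell}(ii), with $d=3$ and $\lceil\theta^2w^2\rceil$ steps, shows that $\chi h$ is within $O(\theta w^3)+o(w^3)$ in $\ell^1$ of a function with Lipschitz constant $C/\theta w$. Here $\theta\in(0,1)$ is arbitrary. So the functions $h(\lfloor w\,\cdot\rfloor)$ are precompact in $L^1_{\rm loc}((-\lambda,\lambda)^3)$. Each limit takes the values $0$ and $1$, is constant along $\nu^\perp$ and is nonincreasing along $\E Y^3$. It is therefore the indicator of a set $\{\ell\le\text{const}\}$.

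By \eqref{eq:loc} with $V=\1_\D$, the nonzero values of $\1_\D(\1_{E^S}-\1_{\ell\le S})$ in $B_k$ all have the same sign, apart from $o(w^3)$ sites. Using \eqref{eq:col}, and \eqref{eq:d} for the sites outside $B_k$, we get
\[
\E|\varphi|\1_\D=\bE\big|\D\cap(E^S\triangle\{\ell\le S\})\big|_0\le\bE|\psi^S|+Cw/\lambda+o(w).
\]
This applies to every subsequence and every $\lambda$. So \eqref{eq:psi} gives $\E|\varphi|\1_\D=o(w)$.

\emph{Step 6: conclusion.} Fix $\theta>0$ and $r\ge1$. With probability tending to one, every $y\in B_r$ with $m(y)\ge0$ has $u(y)>-\theta w$. For $m(y)=0$ this follows from Step 5, and for $m(y)>0$ from $\mu\varphi\to0$. Suppose also that $N(0)<r$, and let $s\le-\theta w$. Then the component of $0$ in $E^s$, if any, lies in $E^-\cap B_r$, so $0\notin F^s$. By symmetry, $\Phi/w\to0$ in probability. With Proposition~\ref{prop:RH} this gives $\|\Phi\|_3=o(w)$, which contradicts $w=1+\|\Phi\|_3\to\infty$.
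\end{proof}

\begin{theorem}\label{thm:bounded}
If the face of $\W$ with normal $\nu$ contains a disc, then $\sup_{n\ge0}w(2^{-n})<\infty$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:key}, $w^2\le C+(\gamma/\mu)^{8/9}$ for all small $\mu$. Put $\gamma_n=\sup_{j\ge n}\gamma(2^{-j})$. Summing \eqref{eq:dyadic} and using $\gamma(0+)=0$, we get for large $n$
\[
\gamma_n\le C\sum_{j>n}\big(2^{-j}+2^{-j/9}\gamma_n^{8/9}\big)\le C2^{-n}+C2^{-n/9}\gamma_n^{8/9}.
\]
Hence $\gamma_n\le C2^{-n}$, and so $w(2^{-n})\le C$.
\end{proof}

\section{Absence of facets}\label{sec:end}

The last ingredient is a form of the Aizenman--Wehr argument \cite{AW,BK96}. It makes no assumption on $\W$.

\begin{proposition}\label{prop:AW}
We have $\E|\varphi|\1_\D\to\infty$ as $\mu\to0$.
\end{proposition}
\begin{proof}
Suppose that $\E|\varphi|\1_\D$ stays bounded along a sequence $\mu\to0$. Fix an integer $b\ge1$ with $\rho b\ge4\E|\varphi|\1_\D$ along it. Let $\Sigma=\{0<\ell-S\le b\}$ and
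\[
\kappa^+_v=|E^{S+b}\cap\Sigma|_v,\qquad\kappa_v^-=|E^S\cap\Sigma|_v .
\]
Counting only the sites of $\D$, we have $\bE(\kappa^+_0-\kappa^-_0)\ge\rho b-2\E|\varphi|\1_\D\ge\rho b/2$.

Let $\eta=\lambda/L$ on $\Sigma\cap(Q_L\times\Z)$ and $\eta=0$ elsewhere. Then $\|\eta\|^2\le9\lambda^2b$ for every $L\ge1$. Let $A$ be the part of $E^{S+b}(\xi+\eta)\setminus E^S(\xi)$ above $Q_L$. Since $\eta\ge0$, this difference is contained in $E^{S+b}(\xi)\setminus E^S(\xi)$, which has on average $b$ sites per column. The two fields differ by $\eta-\mu b$. So Lemma~\ref{lem:ex}(a) gives
\[
\frac\lambda L\sum_{v\in Q_L}\big(\bE\kappa^+_v(\xi+\eta)-\bE\kappa^-_0\big)\le\bE\eta(A)\le CbL+C\mu b^2L^2,
\]
with an absolute constant $C$.

Pass to a subsequence along which the bounded variables $\kappa_0^\pm$ converge weakly in $L^2(\bP)$. By the first part of Lemma~\ref{lem:CM}, the inequality holds for the limits, without the last term. Now let $L\to\infty$. Translate $v$ to the origin and apply the second part of Lemma~\ref{lem:CM}, conditionally on $S$. This shows that $\bE\kappa_v^+(\xi+\eta)\to\bE\kappa_0^+$ uniformly in $v$. We obtain $2\lambda\rho b\le Cb$, which is false for large $\lambda$.
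\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The statements on $\tau$ are in Proposition~\ref{prop:W}. Since $\E|\varphi|\1_\D\le w$, Theorem~\ref{thm:bounded} and Proposition~\ref{prop:AW} show that no face of $\W$ contains a disc. The face with normal $e_3$ is convex and invariant under the rotation by $\pi/2$ about $e_3$. It is therefore a single point of that axis. This face is the subdifferential of $\tau$ at $e_3$, which gives the last assertion.
\end{proof}

\appendix

\section{The pure phases}\label{app:bulk}

\begin{proof}[Proof of Proposition~\ref{prop:P}]
We follow \cite{DZ}. Let $\Gamma(\xi)=\min_{E\subset B_L}H(E)-\frac12\xi(B_L)$. Let $\xi^A$ be $\xi$ with its sign reversed on $A$, and put $\Delta_A=\Gamma(\xi)-\Gamma(\xi^A)$. Let $K$ be a component of a set $E\subset B_L$. Reversing both spins and field on $\bar K$ removes exactly the edges $\partial\bar K$ from $\partial E$. Hence
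\begin{equation}\label{eq:DZ}
H(E)-\min_{E'\subset B_L}H(E')\ge|\partial\bar K|-\Delta_{\bar K}.
\end{equation}
As a function of the field on $A\triangle A'$, the difference $\Delta_A-\Delta_{A'}$ is odd and has Lipschitz constant at most $|A\triangle A'|^{1/2}$. So
\[
\PR(\Delta_A-\Delta_{A'}>t)\le\exp\big(-t^2/2\eps^2|A\triangle A'|\big).
\]

We use the following result of \cite{FFS}. Consider the finite connected sets $A\ni0$ with connected complement and $|\partial A|=n$. Let $A_j$ be the union of the dyadic cubes of side $2^j$ which are at least half filled by $A$. Then $|\partial A_j|\le Cn$ and $|A_j\triangle A_{j+1}|\le C2^jn$, and $A_j$ takes at most $\exp(C(j+1)n4^{-j})$ values. In particular $A_j=\emptyset$ once $4^j>Cn$.

Chaining with the thresholds $cn2^{-j/4}$, the probability that $\Delta_A>n/2$ for one of these sets is at most
\[
\sum_{4^j\le Cn}\exp\big(C(j+1)n4^{-j}-cn2^{-3j/2}/\eps^2\big)\le C\exp(-cn^{1/4}/\eps^2)
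\]
for small $\eps$, uniformly in $L$.

Apply \eqref{eq:DZ} to the minimizer, and to its union with $K$. The minimizers converge locally to $E^-$. A large component of $E^-$, or a set $K$ violating (ii), is therefore visible for all large $L$. Fatou's lemma and the isoperimetric inequality $|\partial\bar K|\ge6|K|^{2/3}$ give a stretched exponential tail for the least admissible $N(0)$. They also give $\PR(0\in E^-)\le Ce^{-c/\eps^2}$. The complement of $E^+$ is handled by symmetry.
\end{proof}

Almost surely, if $E'\subset E$ are ground states for $\xi$, then
\begin{equation}\label{eq:inf}
\text{all components of }E\setminus E'\text{ are infinite.}
\end{equation}
Indeed, Lemma~\ref{lem:ex}(a) gives $H(E'\cup A)=H(E')$ for a finite component $A$, so $\xi(A)$ would be an integer.

\begin{proof}[Proof of Lemma~\ref{lem:loc}]
First let $(\xi,E,F)$ have a translation invariant law, where $E$ is a ground state for $\xi$ and $F$ is a union of components of $E$. We claim that almost surely $F\cap\D$ is empty or equal to $\D$.

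Call an edge $(x,y)$ \emph{separating} if $x$ lies in an infinite component $\mathcal C$ of $E$ and $y$ in an infinite component of $\Z^3\setminus\mathcal C$. Let $E_L=E^-\cup(E\cap B_L)$. By Lemma~\ref{lem:ex}(a), $H(E_L)-H(E^-)\le CL^2$. The left side is the sum of the nonnegative numbers $H(E^-\cup K)-H(E^-)$ over the components $K$ of $E_L$, all of which are finite. Consider a separating edge with $x\in B_{L/2}$ and $N(x)\le L/2$. The component $K$ of $x$ in $E_L$ has at least $N(x)$ sites, and the edge belongs to $\partial\bar K$. By Proposition~\ref{prop:P}(ii) there are at most $CL^2$ such edges. By translation invariance there is no separating edge at all.

If $E=E^-$, then $F\cap\D=\emptyset$. Otherwise $E$ has an infinite component $\mathcal C$, by \eqref{eq:inf}. Its complement has only finite components. Using \eqref{eq:inf} twice more, we get $E=E^+$ and then $\D\subset\mathcal C$. This proves the claim.

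Now fix $R$. Call $x$ \emph{irregular} for $F$ if $F$ contains some, but not all, of $\D\cap B_R(x)$. Choose $F_k\in\F_k$ with the most irregular points in $B_k$, together with its ground state $E_k$. Recentre $(\xi,\D,E_k,F_k)$ at a uniform point of $B_k$. The average of $|f-\xi|$ over $B_k$ tends to zero, so every limit in law is of the type just considered. Hence the expected fraction of irregular points tends to zero. This remains true if $R=R(k)\to\infty$ slowly enough.

Let $h_F(x)=1$ if $\D\cap B_R(x)\subset F$, and $h_F(x)=0$ otherwise. At the points which are not irregular, $[V\1_F]_R=h_F[V]_R$. So \eqref{eq:loc} follows from the ergodic theorem. Finally, for convex $\Omega$ we have $V(F\cap\Omega)=\sum_{x\in\Omega}[V\1_F]_R(x)+O(Rk^2)$, and $\Theta_k(V)$ is bounded.
\end{proof}

\section{Surface tension and flows}\label{app:W}

\begin{proof}[Proof of Proposition~\ref{prop:W}]
The set $\W'=\{\E X:X\in\X\}$ is convex, compact and invariant under the symmetries of the cube. Let $\tau'$ be its support function. Let $\Pi=\{\ell\le0\}$, and let $a_L$ be the area in \eqref{eq:tau} divided by $|\nu|$. By spin reversal, $\E G_L(A)=\E G_L(A^c)$ for deterministic $A$. So we must show that
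\[
\Delta_L=G_L(\Pi)+G_L(\Pi^c)-G_L(\Z^3)-G_L(\emptyset)
\]
has mean $2\tau'(\nu)a_L+o(L^2)$.

Let $X,X'\in\X$ be optimal for $\nu$ and $-\nu$. Put $A=E^-\cup(\D\cap\Pi)$ and $A'=E^-\cup(\D\setminus\Pi)$. Below, all sums over edges, including slacks, are restricted to the edges touching $B_L$. Let $Z_L$ be the flux of $(X-X')\1_\D$ through $\partial\Pi$. By \eqref{eq:YD}, $\E Z_L=2\tau'(\nu)a_L+O(L)$. If $E,E'$ agree with $A,A'$ off $B_L$, then
\begin{equation}\label{eq:four}
H^L(E)+H^L(E')-H^L(E^+)-H^L(E^-)\ge Z_L+\Sl^X(E)+\Sl^{X'}(E'),
\end{equation}
with equality if both sets lie between $E^-$ and $E^+$. Indeed, for $(E,E')=(A,A')$ both sides equal twice the number of edges of $\partial\Pi$ contained in $\D$. The general case follows from \eqref{eq:cal}, since $\xi+\dv X=\xi+\dv X'=m$.

\emph{Lower bound.} The function $G_L$ is submodular, being a partial minimum of a submodular function. Regard it as a function of two arguments, the exterior configurations in $\Pi$ and in $\Pi^c$. Its mixed second differences are nonpositive and add up under subdivision. Subdividing along $\emptyset\subset E^-\subset E^+\subset\Z^3$ in both arguments, and then using \eqref{eq:four}, we get
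\[
\Delta_L\ge G_L(A)+G_L(A')-G_L(E^+)-G_L(E^-)\ge Z_L .
\]

\emph{Upper bound.} Fix $\mu>0$. In $B_L$ let $E=E^-\cup(\D\cap E^S)$, and define $E'$ in the same way from $-\nu$. Since $\varphi$ is bounded, these sets agree with $A,A'$ outside a slab $\{|\ell|\le C/\mu+C\}$. By \eqref{eq:zeta}, the left side of \eqref{eq:four} has mean at most $(2\tau'(\nu)+C\gamma)a_L+o(L^2)$.

Outside the slab, replace the phases $E^\pm$ in $E$ and $E'$ by the minimizers $E_L^\pm$ with full and empty exterior. Impose the exterior conditions $\Pi$ and $\Pi^c$. The resulting sets are competitors for $G_L(\Pi)$ and $G_L(\Pi^c)$. Subtract $H^L(E^+_L)+H^L(E^-_L)$ from the sum of their energies. All terms away from the slab cancel, as they do in \eqref{eq:four}. The remaining terms agree with those of \eqref{eq:four}, except at the boundary of $B_L$ and where $E_L^\pm$ differs from $E^\pm$. By local convergence, these exceptions contribute $o(L^2)$ in mean. Letting $\mu\to0$ gives $\tau=\tau'$, and hence $\W=\W'$.

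\emph{Positivity.} If $\tau$ were not a norm, then $\W'=\{0\}$ by cubic symmetry. Any $X\in\X$ would be optimal for all directions. Intersect the six sets $E^{L+S}$ belonging to the directions $\pm e_i$, intersect with $\D$, and add $E^-$. The resulting set $E$ is a finite modification of $E^-$. For large $L$, \eqref{eq:cal} and \eqref{eq:zeta} give $\bE(H(E)-H(E^-))\le C\gamma(\mu)L^2$.

On the other hand $E\supset\D\cap B_{L/2}$. By \eqref{eq:inf}, each $x\in\D\cap B_{L/4}$ with $N(x)\le L/4$ lies in a component of $E$ with at least $N(x)$ sites. By Proposition~\ref{prop:P}(ii), $H(E)-H(E^-)$ is at least the number of such $x$ raised to the power $2/3$. So its mean is at least $cL^2$. This contradicts $\gamma(0+)=0$.
\end{proof}

\end{document}
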